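\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{cor*}{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\eps{\varepsilon}
\newcommand\Int{\operatorname{int}}
\newcommand\pr{\operatorname{pr}}
\newcommand\slk{\operatorname{sl}}

\title[Closed orbits and contact structures seen from the interior]{Knot theory of symplectic boundaries: closed orbits and contact structures seen from the interior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Eliashberg and Hofer asked how much of the boundary of a symplectic manifold is determined by its interior. We consider $4$-manifolds with generic convex boundary. We prove that the interior determines the link type of every finite set of closed Reeb orbits. When the boundary is a rational homology sphere, we deduce that the interior determines the contact structure on the boundary.
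\end{abstract}

\maketitle

\section{Introduction}

The convex boundary of a compact symplectic manifold carries a contact structure and a Reeb flow. A symplectomorphism between two interiors need not extend to the boundaries, so it is not clear that either object can be recovered from the inside. Eliashberg and Hofer \cite{EH} asked to what degree the interior determines the boundary. They found domains with symplectomorphic interiors whose characteristic flows are not conjugate, and Cieliebak \cite{Cie} gave further examples.

The first positive answer is due to Cieliebak, Floer, Hofer and Wysocki \cite{CFHW}: for nondegenerate boundaries, the interior determines the periods of the closed orbits. Hutchings \cite{Hzeta} recovered a zeta function, which also involves covering multiplicities. Other quantities computed from filtered symplectic homology, such as barcode entropy, are determined as well \cite{CGGM}, and the $4$-ball is determined by its interior among Liouville domains (see \cite{CG}). To our knowledge, the general results so far do not say how the closed orbits are knotted, or which contact structure the boundary carries. We address both questions in dimension four.

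Throughout, $X$ and $X'$ are compact symplectic $4$-manifolds with connected convex boundaries $(Y,\lambda)$ and $(Y',\lambda')$, and $\xi$, $\xi'$ are the contact structures. The word \emph{generic} refers to an explicit $C^\infty$-residual set of contact forms (Definition \ref{def:generic}). A \emph{Reeb link} is a finite union of simple closed orbits, oriented by the flow.

\begin{thmintro}
Suppose that $\lambda$ and $\lambda'$ are generic, and that there is a symplectomorphism $\Int X'\to\Int X$ which is exact near the boundary. Then each simple closed orbit $\alpha$ of $\lambda$ has the same period as exactly one simple closed orbit $\alpha'$ of $\lambda'$, and conversely. For every Reeb link $\alpha_1\cup\dots\cup\alpha_k$, there is an orientation preserving diffeomorphism $Y'\to Y$ which sends each oriented orbit $\alpha_i'$ onto $\alpha_i$.
\end{thmintro}

Exactness is automatic when $H^1(Y;\R)=0$. In the classical setting we obtain the following.

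\begin{cor*}
If two generic star-shaped domains of $\R^4$ have symplectomorphic interiors, then their Reeb links with equal periods are isotopic in $S^3$ and have equal self-linking numbers.
\end{cor*}

The proof resembles an argument of Barthelm\'e and Fenley \cite{BF}. To show that homotopic closed orbits of a skewed $\R$-covered Anosov flow are isotopic, they join the orbits by an annulus of geometric origin, and use the geometry to control its self-intersections. Here the orbits belong to two different flows, and we join them by holomorphic annuli, whose self-intersections are ruled out by positivity.

Holomorphic annuli of this kind were used by Alves and Meiwes \cite{AM} and by Hutchings \cite{Hbraid} to prove braid stability for surface maps, and by Alves, Dahinden, Meiwes and Pirnapasov \cite{ADMP} to study the entropy of Reeb flows. We construct ours as in \cite{Hbraid,ADMP}. For surface maps, the slices of an annulus form an isotopy. In our case there is no such slicing, and the annuli only give a degree one map between the link exteriors. We conclude by exchanging the roles of the two boundaries.

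\vskip .1in
Knowing the knots allows us to go after the contact structure. The analogous question for symplectizations has a negative answer in higher dimensions: Courte \cite{Cou} found contact manifolds which are not diffeomorphic but have exact symplectomorphic symplectizations. We call $\lambda$ \emph{balanced} if the convex cone generated in $H_1(Y;\R)$ by the classes of its closed orbits is a linear subspace.

\begin{thmintro}
Under the hypotheses of Theorem A, if $\lambda$ is balanced then $(Y,\xi)$ and $(Y',\xi')$ are contactomorphic.

In particular, suppose that $Y$ is a rational homology sphere and that $\lambda$ and $\lambda'$ are generic. If $X$ and $X'$ have symplectomorphic interiors, then they have contactomorphic boundaries.
\end{thmintro}

For this we show that some Reeb link of $\lambda$ is the binding of a rational open book with positive multiplicities. Theorem A carries this open book to $Y'$, together with its self-linking number. A theorem of Etnyre and Van Horn-Morris \cite{EV} then identifies $\xi'$.

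We do not settle the question for degenerate contact forms, nor for generic forms that are not balanced. Theorems \ref{thm:links} and \ref{thm:contact} state exactly what the proofs use.

\section{Background}

\subsection{Convex boundaries}
That $(Y,\lambda)$ is the convex boundary of $(X,\omega)$ means that a collar of $\partial X$ is identified with $\big((-c,0]\times Y,\, d(e^s\lambda)\big)$. We orient $Y$ by $\lambda\wedge d\lambda$ and $\xi=\ker\lambda$ by $d\lambda$. The Reeb vector fields of $\lambda$ and $\lambda'$ are denoted by $R$ and $R'$.

A symplectomorphism $\phi\colon\Int X'\to\Int X$ is proper, so it sends a thin enough collar of $Y'$ into any given collar of $Y$. We say that $\phi$ is \emph{exact near the boundary} if the closed form $\phi^*(e^s\lambda)-e^{s'}\lambda'$ is exact outside a compact set. Then $\phi^{-1}$ has the same property. The condition always holds if $H^1(Y;\R)=0$.

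\subsection{Generic contact forms}
A \emph{Reeb cycle} is a finite sum $\nu=\sum w_i\gamma_i$ of distinct simple closed orbits with nonzero real weights. It is \emph{positive} if all the weights are positive. It has a class $[\nu]\in H_1(Y;\R)$, and it defines the signed measure $f\mapsto\sum w_i\int_{\gamma_i}f\lambda$.

\begin{defin}\label{def:generic}
The form $\lambda$ has \emph{simple spectrum} if it is nondegenerate and distinct closed orbits, iterates included, have distinct periods. It is \emph{equidistributed} if $\lambda\wedge d\lambda$ is a weak limit of positive Reeb cycles. It is \emph{generic} if it has both properties.
\end{defin}

A nondegenerate form has finitely many closed orbits below any period, and the periods of the simple ones can be perturbed independently. So simple spectrum is a residual condition. For the second property we have:

\begin{thm}[Irie \cite{Irie}]
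On a closed contact $3$-manifold, the equidistributed forms are $C^\infty$-residual among the forms defining the contact structure.
\end{thm}

\subsection{Transverse links and open books}
Let $L$ be a link positively transverse to $\xi$, let $N$ be a thin tubular neighborhood of $L$, and let $E=Y-\Int N$ be the exterior. Along $L$, the bundle $\xi$ is canonically isomorphic to the normal bundle. So the radial vector field of $N$ defines, up to homotopy, a nonvanishing section of $\xi$ over $\partial E$. To obtain it, one may project the radial field to $\xi$ along any vector field which is positively tangent to $L$. We denote the relative Euler class of this section by
\[
e(\xi,L)\in H^2(E,\partial E;\Z).
\]
If $S$ is a Seifert surface for $L$, the self-linking number is $\slk_\xi(L,S)=-\langle e(\xi,L),[S]\rangle$.

An open book supports a contact structure, which is unique up to isotopy \cite{Gir}. It can be recognized as follows.

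\begin{thm}[Etnyre, Van Horn-Morris \cite{EV}]\label{thm:EV}
Let $(Y,\xi)$ be a closed tight contact $3$-manifold with zero Giroux torsion. Let $B$ be a transverse link which is the binding of an open book with page $S$. If $\slk_\xi(B,S)=-\chi(S)$, then $\xi$ is isotopic to the contact structure supported by this open book.
\end{thm}

The convex boundary of a compact symplectic $4$-manifold is tight, by Gromov and Eliashberg \cite{Eli}, and has zero Giroux torsion, by Gay \cite{Gay}. So the theorem applies to both $\xi$ and $\xi'$.

\subsection{Maps between link exteriors}
We will use three standard facts (see \cite{AFW}). Fundamental groups of compact $3$-manifolds are residually finite, hence Hopfian: every surjective endomorphism is an isomorphism. The fundamental group of a compact irreducible $3$-manifold with incompressible boundary is not a nontrivial free product. A closed simply connected $3$-manifold is a sphere. We also need:

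\begin{thm}[Waldhausen {\cite[Theorem 6.1]{Wal}}]\label{thm:wal}
Let $E$ and $E'$ be compact, connected, orientable, irreducible $3$-manifolds with nonempty incompressible boundary. Let $p\colon E'\to E$ induce an isomorphism of fundamental groups and restrict to a diffeomorphism $\partial E'\to\partial E$. Then $p$ is homotopic, relative to the boundary, to a diffeomorphism.
\end{thm}

\subsection{Holomorphic curves}\label{sec:curves}
An almost complex structure $J$ on $\R\times Y$ is \emph{cylindrical} if it is $\R$-invariant, sends $\partial_s$ to $R$, and restricts to a complex structure on $\xi$ compatible with $d\lambda$. We consider punctured holomorphic curves, asymptotic to nondegenerate closed orbits, in symplectizations and in completed exact cobordisms. We use the following facts; see \cite{Wen} for a general reference.

\begin{itemize}
\item \emph{Action.} By Stokes' theorem, a nonconstant curve has a positive puncture, and the total action of its positive ends is at least that of its negative ends. In a symplectization, a cylinder whose two ends have equal action is the trivial cylinder over a closed orbit.
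\item \emph{Transversality.} Trivial cylinders are regular, of index $0$. Consider the curves whose components are distinct and somewhere injective, and each meet a given open set. They are regular after a generic perturbation of $J$ in that set. The same holds for one-parameter families.
\item \emph{Compactness} \cite{BEHWZ}. A sequence of cylinders with fixed asymptotic orbits has a subsequence converging to a stable holomorphic building. This holds both for converging almost complex structures and when a neck is stretched along a nondegenerate contact type hypersurface.
\item \emph{Adjunction} \cite[\S3.3]{Hnotes}. If the components of $C$ are distinct and somewhere injective, then
\begin{equation}\label{eq:adj}
c_\tau(C)=\chi(C)+Q_\tau(C)+w_\tau(C)-2\delta(C).
\end{equation}
The terms $c_\tau$ and $Q_\tau$ depend only on the relative homology class of $C$, and $w_\tau$ is the writhe of the asymptotic braids. The integer $\delta(C)\geq 0$ vanishes exactly when $C$ is embedded.
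\end{itemize}

\section{Fibered links of closed orbits}

We begin with a result about a single flow, which provides the links to which the later arguments apply. Given a Reeb link $L$, let $Y_L$ be the real oriented blow-up of $Y$ along $L$. It is diffeomorphic to the exterior of $L$. The field $R$ extends to a smooth vector field on $Y_L$, tangent to the boundary.

\begin{defin}
A nonempty Reeb link $L$ is a \emph{Birkhoff link} if there is a smooth map $\Theta\colon Y_L\to\R/2\pi\Z$ with $d\Theta(R)>0$ everywhere. It is a \emph{positive} Birkhoff link if $\Theta$ can be chosen with positive degree on the oriented meridian of every component.
\end{defin}

Such a map $\Theta$ is a fibration. Any Reeb link containing a Birkhoff link is again a Birkhoff link, as one sees by pulling back $\Theta$.

Colin, Dehornoy, Hryniewicz and Rechtman \cite{CDHR} were the first to obtain Birkhoff sections from equidistribution. The underlying ideas are the relation between action and linking \cite{BHS} and Ghys' linking of invariant measures \cite{Ghys}. We need to control the signs along the binding, so we give a direct proof.

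\begin{prop}\label{prop:birkhoff}
An equidistributed contact form has a Birkhoff link. If the form is also balanced, then it has a positive Birkhoff link.
\end{prop}

\begin{proof}
Let $\nu_n$ be positive Reeb cycles converging to $\nu_\infty=\lambda\wedge d\lambda$. For a closed $1$-form $\sigma$, we have $\langle\sigma,[\nu_n]\rangle\to\int_Y\sigma\wedge d\lambda=0$. So $[\nu_n]\to0$. Choose closed orbits $c_1,\dots,c_d$ whose classes are a basis of the span of the classes of all closed orbits. Then $[\nu_n]=\sum_j t_{n,j}[c_j]$ with $t_{n,j}\to0$, and we replace $\nu_n$ by $\nu_n-\sum_j t_{n,j}c_j$. If $\lambda$ is balanced, each $-[c_j]$ is the class of a fixed positive cycle, so we can make this correction with positive weights.

We now have $[\nu_n]=0$, and both $\nu_n$ and $|\nu_n|$ converge weakly to $\nu_\infty$. In the balanced case $\nu_n$ is still positive. Let $L_n$ be the support of $\nu_n$. We will construct a closed $1$-form on $Y_{L_n}$ that measures linking with $\nu_n$, and whose value on $R$ tends uniformly to $1$.

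Cover $Y$ by finitely many flow boxes $V_a$. Let $z_a\colon V_a\to D\subset\C$ be the projection along the flow to a transverse disk, oriented by $d\lambda$. Choose compact sets $K_a\subset V_a$ whose interiors cover $Y$, and functions $\chi_a\in C_c^\infty(D)$ with $\chi_a\circ z_a=1$ near $K_a$. For $n\leq\infty$, the restriction of $\nu_n$ to $V_a$ is the product of flow time and a measure $\tau_a^n$ on $D$. Here $\tau_a^\infty=d\lambda$, and both $\tau_a^n$ and $|\tau_a^n|$ converge weakly to it. Set
\[
\eta_a^n=z_a^*\left(\frac1{2\pi}\int_D d_z\arg(z-w)\,\chi_a(w)\,d\tau_a^n(w)\right).
\]
Then $\eta_a^n(R)=0$. The form $\eta_a^\infty$ is smooth, and $d\eta_a^\infty=d\lambda$ near $K_a$. For finite $n$, the form $\eta_a^n$ is closed and smooth on the blow-up along $L_n$. Near $K_a$, its period on the meridian of a strand of $L_n$ is the weight of that strand.

\begin{claim}\label{claim:overlap}
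Each point $x\in K_a\cap K_b$ has a neighborhood, independent of $n$, on which $\eta_a^n-\eta_b^n=dg^n$. Here $g^\infty$ is smooth, $g^n$ is smooth on the blow-up along $L_n$, and $g^n\to g^\infty$ uniformly.
\end{claim}

\begin{proof}
Near $x$ we have $z_b=\psi\circ z_a$, where $\psi$ is an orientation preserving diffeomorphism defined on a small disk $\Delta$ centered at $z_a(x)$. It sends $\tau_a^n$ to $\tau_b^n$. At the center, write $d\psi=A\,dz+B\,d\bar z$, so that $|A|>|B|$. If $\Delta$ is small, the quotient $(\psi(z)-\psi(w))/(z-w)$ stays in the half-plane $\{\zeta : \operatorname{Re}(\zeta/A)>0\}$. Therefore
\[
k(z,w)=-\frac1{2\pi}\arg\frac{\psi(z)-\psi(w)}{z-w}
\]
has a bounded branch which is smooth off the diagonal. For fixed $w$, it is smooth in polar coordinates centered at $w$.

Take $\kappa\in C_c^\infty(\Delta)$ equal to $1$ near a smaller closed concentric disk $\Delta_0$. Split the two integrals defining $\eta_a^n$ and $\eta_b^n$ using
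\[
\chi_a=\kappa+(\chi_a-\kappa),\qquad \chi_b=\kappa\circ\psi^{-1}+(\chi_b-\kappa\circ\psi^{-1}).
\]
For $z\in\Delta_0$, the first terms contribute to $\eta_a^n-\eta_b^n$ the differential of
\[
\int k(z,w)\,\kappa(w)\,d\tau_a^n(w).
\]
In the second terms the pole stays away from $\Delta_0$, respectively $\psi(\Delta_0)$. So they contribute differentials of integrals of smooth kernels, compactly supported in $w$. The sum of these integrals is $g^n$. For $n=\infty$ the identity $dg^\infty=\eta_a^\infty-\eta_b^\infty$ holds in the sense of distributions, so $g^\infty$ is smooth.

Integrals of continuous compactly supported kernels converge uniformly in $z$, by weak convergence. For $k$, use a cutoff to remove the region $|z-w|\leq r$. What remains is a continuous kernel. The error is at most a constant times $\sup_z|\tau_a^n|(\{|w-z|\leq 2r\})$, whose upper limit as $n\to\infty$ is $O(r^2)$. Letting $r\to0$ proves the claim.
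\end{proof}

Now choose a finite cover of $Y$ by small convex balls $U_i$, each contained in some $K_{a(i)}$, and write $\eta_i^n=\eta^n_{a(i)}$. If the balls are small enough, the claim gives functions $g_{ij}^n=-g_{ji}^n$ on $U_i\cap U_j$ with $dg_{ij}^n=\eta_i^n-\eta_j^n$. Notice that $dg_{ij}^n(R)=0$.

The sums $g_{ij}^n+g_{jk}^n+g_{ki}^n$ are constants, which converge as $n\to\infty$. They form a \v{C}ech cocycle. Up to sign, it represents the cohomology class of the current given locally by $d\eta_i^n$. This class is Poincar\'e dual to $[\nu_n]$ for finite $n$, and it is $[d\lambda]$ for $n=\infty$. So it is always zero. Fix a linear right inverse of the coboundary map on its image. It gives convergent constants which we subtract from the $g_{ij}^n$, after which $g_{ij}^n+g_{jk}^n+g_{ki}^n=0$.

Let $(\rho_j)$ be a partition of unity subordinate to $(U_j)$. The forms $\eta_i^n-d\big(\sum_j\rho_jg_{ij}^n\big)$ agree on the overlaps, and so define a global form $\eta^n$. On $U_i$,
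\[
\eta^n(R)=-\sum_j d\rho_j(R)\,g_{ij}^n.
\]
Hence $\eta^n(R)\to\eta^\infty(R)$ uniformly. The form $\lambda-\eta^\infty$ is smooth and closed on $Y$. So $\eta^n+\lambda-\eta^\infty$ is a closed form on $Y_{L_n}$ whose value on $R$ tends uniformly to $1$. Its periods on the meridians are the weights of $\nu_n$.

Fix a large $n$, and add a small closed form to make all the periods rational. This keeps the positivity on $R$ and the signs on the meridians. A positive multiple of the result is the differential of the required map $\Theta$.
\end{proof}

\section{Link types of closed orbits: Proof of Theorem A}

We will compare Reeb links through the following relation.

\begin{defin}
Let $L=\bigcup\alpha_i\subset Y$ and $L'=\bigcup\alpha'_i\subset Y'$ be nonempty transverse links. A \emph{domination} of $L$ by $L'$ is a smooth map $P\colon Y'\to Y$ such that:
\begin{itemize}
\item for some tubular neighborhoods $N$ and $N'$ we have $P^{-1}(N)=N'$, and $P\colon N'\to N$ is an orientation preserving diffeomorphism sending each oriented $\alpha_i'$ onto $\alpha_i$;
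\item there is an isomorphism of oriented bundles $\xi'\to P^*\xi$ which, along $L'$, is the map induced by $dP$ on the normal bundles.
\end{itemize}
\end{defin}

A domination has degree one. It pulls $e(\xi,K)$ back to $e(\xi',K')$ for every pair of corresponding sublinks $K\subset L$ and $K'\subset L'$. Here is a more precise version of Theorem A.

\begin{thm}\label{thm:links}
Suppose that $\lambda$ and $\lambda'$ have simple spectrum, and let $\phi\colon\Int X'\to\Int X$ be a symplectomorphism which is exact near the boundary. Then equality of periods defines a bijection $\alpha\mapsto\alpha'$ between the simple closed orbits. If $\lambda$ has a Birkhoff link, then for every Reeb link $L$ there is a domination of $L$ by the corresponding link $L'$ which is a diffeomorphism.
\end{thm}

Theorem A follows from this statement and Proposition \ref{prop:birkhoff}. So does the corollary, since orientation preserving diffeomorphisms of $S^3$ are isotopic to the identity \cite{Cerf}.

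\begin{proof}[Proof of Theorem \ref{thm:links}]
We will place a copy of $Y'$ between two nearby copies of $Y$, join the two copies of $L$ by holomorphic annuli, and look at how these annuli cross $Y'$.

Let $L=\alpha_1\cup\dots\cup\alpha_k$, let $T_i$ be the period of $\alpha_i$, and let $T=\max T_i$. By nondegeneracy, there is $\rho>0$ which is smaller than every period of $\lambda$ and of $\lambda'$, and such that for each $i$ no period of $\lambda$ or $\lambda'$ other than $T_i$ lies within $\rho$ of $T_i$. Choose $\ell>0$, smaller than the width of the collar of $Y$, with
\begin{equation}\label{eq:thin}
(e^\ell-1)\,T<\rho.
\end{equation}
Then choose $0<\eps\leq\ell$ so small that $\phi$ is exact on $(-2\eps,0)\times Y'$ and sends it into $(-\ell,0)\times Y$. The hypersurface $\Sigma=\phi(\{-\eps\}\times Y')$ cuts $[-\ell,0]\times Y$ into an upper part $W_+$ and a lower part $W_-$.

By exactness, we can add to $e^s\lambda$ an exact form supported near $\Sigma$ so that the result equals $\phi_*(e^{s'}\lambda')$ near $\Sigma$. Thus $W_+$ is an exact cobordism with positive boundary $(Y,\lambda)$ and negative boundary $(Y',e^{-\eps}\lambda')$. Likewise $W_-$ is an exact cobordism with positive boundary $(Y',e^{-\eps}\lambda')$ and negative boundary $(Y,e^{-\ell}\lambda)$.

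We view $[-\ell,0]\times Y$ inside the symplectization $\R\times Y$. Fix a cylindrical $J_0$. Let $\mathcal J$ be the space of almost complex structures which are compatible with $d(e^s\lambda)$ and equal to $J_0$ outside $(-\ell,0)\times Y$. For $J\in\mathcal J$, let $\mathcal M_i(J)$ be the space of unparametrized $J$-holomorphic cylinders with one positive and one negative end, both at $\alpha_i$, in the relative homology class of $\R\times\alpha_i$. These cylinders have index $0$. They are somewhere injective, because $\alpha_i$ is simple.

The neck along $\Sigma$ can be stretched within $\mathcal J$. Indeed, near $\Sigma$ take a fixed complex structure on $\xi'$ and set $J\partial_{s'}=f(s')R'$, where $f$ is positive and has a large integral on each side of $\Sigma$.

\begin{claim}\label{claim:breaking}
Let $u_n\in\mathcal M_i(J_n)$. If $J_n$ converges to $J\in\mathcal J$, then a subsequence of $u_n$ converges to an element of $\mathcal M_i(J)$. If the $J_n$ stretch the neck along $\Sigma$, then a subsequence converges to a building with exactly two components. These are cylinders in the completions of $W_+$ and $W_-$, and they meet along a closed orbit of $\lambda'$ of period $T_i$.
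\end{claim}

\begin{proof}
In both cases, a subsequence converges to a connected building of genus zero, with one puncture at the top and one at the bottom. Starting from any nonconstant component and following positive punctures, we reach the top puncture. Since the genus is zero, each component has exactly one positive puncture, and there are no nodes.

Measure the action of an orbit with $\lambda$, $e^{-\eps}\lambda'$ or $e^{-\ell}\lambda$, according to the level where it occurs. Along the chain of components joining the top puncture to the bottom one, the action does not increase, and it goes from $T_i$ to $e^{-\ell}T_i$. An additional negative puncture of one of these components would therefore have action at most $(1-e^{-\ell})T_i$. Its period would be at most $(e^\ell-1)T_i<\rho$, which is impossible. So the building is a chain of cylinders.

The orbits in this chain have periods in $[e^{-\ell}T_i,e^{\ell}T_i]$. By \eqref{eq:thin}, all these periods are equal to $T_i$. So any level in a symplectization is a trivial cylinder, and by stability there is no such level.
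\end{proof}

\begin{claim}\label{claim:embedded}
For generic $J\in\mathcal J$, there is a smooth family of pairs $(J_t,C_t)$, $t\in[0,1]$, with $J_1=J$ and $C_0=\R\times L$, such that $C_t$ is the union of one cylinder from each $\mathcal M_i(J_t)$. Every $C_t$ is embedded.
\end{claim}

\begin{proof}
Join $J_0$ to $J$ by a generic path in $\mathcal J$, and consider the space of $k$-tuples of cylinders over this path. The cylinders in a tuple are distinct and somewhere injective, and each crosses $(-\ell,0)\times Y$. So this space is a $1$-manifold whose boundary lies over the two ends of the path. It is compact by Claim \ref{claim:breaking}. Over $J_0$ it consists of the single regular point $\R\times L$, since a cylinder with equal actions at both ends is trivial. The arc starting at that point must therefore end over $J$. We parametrize this arc by $t$.

In formula \eqref{eq:adj}, the terms $c_\tau$, $Q_\tau$ and $\chi$ are the same for all the $C_t$. Each asymptotic braid has a single strand, so $w_\tau(C_t)=0$. Hence $\delta(C_t)=\delta(C_0)=0$.
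\end{proof}

We apply this claim to a sequence of structures $J$ which stretch the neck, made generic by perturbations that are supported away from the neck and tend to zero. By Claim \ref{claim:breaking}, the form $\lambda'$ has a closed orbit of period $T_i$. As $L$ was arbitrary, every period of $\lambda$ is a period of $\lambda'$. Using $\phi^{-1}$, we get the converse.

Both spectra are simple, so equality of periods is a bijection between the closed orbits, and this bijection commutes with taking iterates. It therefore matches simple orbits with simple orbits. This proves the first assertion of the theorem. It also shows that our cylinders break along $k$ distinct simple orbits, namely the components $\alpha_i'$ of $L'$.

\begin{claim}\label{claim:domination}
There is a domination of $L$ by $L'$.
\end{claim}

\begin{proof}
Take $J$ far out in the sequence, and let $(J_t,C_t)$ be given by Claim \ref{claim:embedded}. The limit buildings have no level in the symplectization of $Y'$. So, in the middle of the neck, $C_1$ is $C^1$-close to the trivial cylinders over $L'$ (see \cite{BEHWZ,HWZ}). Thus $C_1$ meets $\Sigma$ transversely, in a link which is $C^1$-close to $L'$. After a small isotopy of the identification $\Sigma=Y'$, this link is $L'$. The orbit $\alpha_i'$ is a core circle of the $i$-th cylinder, oriented like its two ends.

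Choose $s_0$ so large that, for all $t$, the part of $C_t$ in $\{|s|\geq s_0\}$ is $C^1$-close to $\R\times L$. Put $Z=[-s_0,s_0]\times Y$. The surfaces $C_t\cap Z$ form an isotopy of properly embedded annuli. By isotopy extension, there are diffeomorphisms $\Psi_t$ of $Z$ with $\Psi_0=\mathrm{id}$ and
\[
\Psi_t(C_t\cap Z)=[-s_0,s_0]\times L.
\]
Let $\pr\colon Z\to Y$ be the projection, let $\Pi_t=\pr\circ\Psi_t$, and let $P$ be the restriction of $\Pi_1$ to $\Sigma=Y'$.

Then $P$ is transverse to $L$ and $P^{-1}(L)=L'$. Moreover, $P$ maps $\alpha'_i$ to $\alpha_i$ with degree one. It preserves the normal orientations, since both are given by the complex orientation of the normal bundle of $C_t$. We can therefore homotope $P$, keeping these properties, first to a diffeomorphism along $L'$ and then to a diffeomorphism of tubular neighborhoods. Shrinking these neighborhoods gives the first condition in the definition.

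The second condition is not affected by this homotopy, so we check it for the original $P$. Consider the complex line bundle $\Lambda_t=\Lambda^2_{\C}(TZ,J_t)$. Let $v_t$ be the vector field along $C_t$ given by the circle coordinate of the conformal cylinders $\R\times S^1$. The map $v\mapsto v_t\wedge v$ identifies the normal bundle of $C_t$ with $\Lambda_t|_{C_t}$.

For $t=0$, the map $v\mapsto R\wedge v$ identifies $\pr^*\xi$ with $\Lambda_0$, and $v_0$ is a positive multiple of $R$. After rescaling, we get an isomorphism of oriented plane bundles $\Lambda_0\to\Pi_0^*\xi$ which, along $C_0$, is the map induced by $d\Pi_0$ on normal bundles. By homotopy extension, such an isomorphism $\Lambda_t\to\Pi_t^*\xi$ exists for every $t$.

Finally, along $\Sigma$ the map $v\mapsto R'\wedge v$ identifies $\xi'$ with $\Lambda_1$, and along $L'$ the field $v_1$ is close to a positive multiple of $R'$. After a small correction near $L'$, the composition $\xi'\to\Lambda_1|_\Sigma\to P^*\xi$ is the required isomorphism.
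\end{proof}

Up to this point, the two boundaries have played symmetric roles. So for every Reeb link $L$ we have a domination $P$ of $L$ by $L'$, and also a domination $Q$ of $L'$ by $L$. It remains to deform $P$ to a diffeomorphism.

It is enough to do this for a larger link, so we may assume that $L$ is a Birkhoff link. Its exterior $E$ fibers over the circle and has nonempty boundary, hence is irreducible. If $\partial E$ is compressible, then $E$ is a solid torus and the fibers are unions of disks. In that case Brouwer's theorem gives one more closed orbit, which we add to $L$. So we may also assume that $\partial E$ is incompressible.

The dominations restrict to proper maps $p\colon E'\to E$ and $q\colon E\to E'$ between the exteriors. They have degree one, so $p_*$ and $q_*$ are surjective on fundamental groups. Since $\pi_1(E)$ is Hopfian, $p_*q_*$ is an isomorphism. Hence $q_*$ is an isomorphism, and so is $p_*$.

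As $p$ is a diffeomorphism on the boundary, it follows that $\partial E'$ is incompressible. Suppose that $E'$ were reducible. Having nonempty boundary, it would be a nontrivial connected sum. Each summand either has a torus in its boundary, or is closed and different from $S^3$. So neither is simply connected, and $\pi_1(E)\cong\pi_1(E')$ would be a nontrivial free product. This is impossible, so $E'$ is irreducible.

By Theorem \ref{thm:wal}, the map $P$ is homotopic to a diffeomorphism, relative to a tubular neighborhood of $L'$. The bundle isomorphism is carried along this homotopy, so the diffeomorphism is still a domination.
\end{proof}

\begin{rem}
Only $\lambda$ needs to be equidistributed in Theorems A and B. For an exact symplectomorphism between the interiors of Liouville domains, it even suffices that $\lambda'$ be nondegenerate. Indeed, the two spectra then agree with multiplicities by \cite{CFHW} (see the discussion in \cite{Hzeta}), so $\lambda'$ has simple spectrum whenever $\lambda$ does.
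\end{rem}

\section{Open books and the contact structure: Proof of Theorem B}

The next proposition says that a positive Birkhoff link, together with its Euler class, determines the contact structure. To reach the setting of Theorem \ref{thm:EV}, we resolve a rational open book into an honest one by cabling, as in \cite{BEV}.

\begin{prop}\label{prop:recognition}
Let $L$ be a positive Birkhoff link of $\lambda$. Let $\zeta$ be a positive contact structure on $Y$ to which $L$ is positively transverse, with $e(\zeta,L)=e(\xi,L)$. If $\xi$ and $\zeta$ are tight and have zero Giroux torsion, then they are isotopic.
\end{prop}

\begin{proof}
We will construct one open book whose binding is transverse to both structures, and which satisfies the equality of Theorem \ref{thm:EV} for both.

Near each component of $L$, choose oriented coordinates $(t,z)\in\R/2\pi\Z\times\C$, with $z=re^{i\theta}$, in which the component is $\{z=0\}$ oriented by $t$. On the tori $\{r=\mathrm{const}\}$, the fibration $\Theta$ is homotopic to $m\theta-nt$ for some integers $m>0$ and $n$. The vector field
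\[
V=m\,\partial_t+(n+1)\,\partial_\theta
\]
is positively tangent to the component. So it is positively transverse to both $\xi$ and $\zeta$ on a thin tube $\{r\leq r_0\}$. Let $N$ be the union of these tubes and $E$ its exterior.

For $r_0$ small, $\Theta$ restricts to a fibration of $E$. Let $S_E$ be a fiber. Projection along $R$ identifies $\xi|_{S_E}$ with $TS_E$, preserving orientations. Along $\partial S_E$, the vectors $R$ and $\partial_r$ and the tangent to $\partial S_E$ are linearly independent. Indeed this holds on the boundary of the blow-up, hence also for small $r_0$. So the radial section becomes a vector field transverse to $\partial S_E$. By the Poincar\'e--Hopf theorem and our hypothesis,
\begin{equation}\label{eq:outside}
\langle e(\zeta,L),[S_E]\rangle=\langle e(\xi,L),[S_E]\rangle=\chi(S_E).
\end{equation}

In each tube, fix $0<b<r_0^m$ and consider the function
\[
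F(t,z)=e^{-int}z^m-b\,e^{it}.
\]
It satisfies $dF(V)=imF$, and $\partial F/\partial z\neq0$ where $F=0$. Let $B$ be the union of the zero sets of these functions. It is a link in the interior of $N$, tangent to $V$, and hence positively transverse to $\xi$ and $\zeta$.

On $N-B$ we have $d(\arg F)(V)=m>0$, and $V$ is tangent to $\partial N$. On each boundary torus, $\arg F$ is therefore a fibration, and it is homotopic to $m\theta-nt$. Homotopic fibrations of a torus over the circle are isotopic. So, after an isotopy in a collar of $\partial E$, the maps $\Theta$ and $\arg F$ fit together into an open book with binding $B$. Since $F$ is holomorphic in $z$, the boundary orientation of $B$ is the one given by $V$.

A page $S$ is the union of $S_E$ and a surface $S_N\subset N$, glued along circles. Projection along $V$ identifies both $\xi$ and $\zeta$ with the tangent bundle of $S_N-B$. The field $V$ is tangent to $\partial N$ and to the small tori $\{|F|=\mathrm{const}\}$ around $B$. So the radial sections along all these tori become vector fields transverse to the boundary of $S_N$. The relative Euler number of either structure over $S_N$ is thus $\chi(S_N)$. Adding this to \eqref{eq:outside}, we get
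\[
\slk_\xi(B,S)=\slk_\zeta(B,S)=-\chi(S_E)-\chi(S_N)=-\chi(S).
\]
By Theorem \ref{thm:EV}, both $\xi$ and $\zeta$ are isotopic to the contact structure supported by this open book.
\end{proof}

Combining this with Theorem \ref{thm:links} gives:

\begin{thm}\label{thm:contact}
Suppose that $\lambda$ and $\lambda'$ have simple spectrum and that $\lambda$ has a positive Birkhoff link. Suppose that there is a symplectomorphism $\Int X'\to\Int X$ which is exact near the boundary. Then, for every Reeb link $K$ of $\lambda$, there is a contactomorphism $(Y',\xi')\to(Y,\xi)$ which sends the corresponding link $K'$ to a link smoothly isotopic to $K$.
\end{thm}

\begin{proof}
Let $L$ be a positive Birkhoff link. By Theorem \ref{thm:links}, there is a diffeomorphism $h\colon Y'\to Y$ which is a domination of $K\cup L$ by $K'\cup L'$. Then $\zeta=h_*\xi'$ is a positive contact structure, $L$ is positively transverse to it, and $e(\zeta,L)=e(\xi,L)$. Both $\xi$ and $\zeta$ are tight with zero Giroux torsion, because $Y$ and $Y'$ are convex boundaries. By Proposition \ref{prop:recognition}, they are isotopic. Composing $h$ with this isotopy gives the contactomorphism.
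\end{proof}

\begin{proof}[Proof of Theorem B]
A generic balanced form has a positive Birkhoff link by Proposition \ref{prop:birkhoff}, so Theorem \ref{thm:contact} applies. If $Y$ is a rational homology sphere, then $\lambda$ is balanced and every symplectomorphism of the interiors is exact near the boundary.
\end{proof}

\begin{rem}
The balancing condition was used only to obtain a positive Birkhoff link. Nondegeneracy enters more seriously, through the gap $\rho$ in \eqref{eq:thin}. We do not know whether two symplectic $4$-manifolds with degenerate convex boundaries can have symplectomorphic interiors while their boundaries are not contactomorphic.
\end{rem}

\end{document}
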